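\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsfonts,amsmath,amssymb}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\ovt}{\bar\otimes}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}

\title{Representing metric spaces \\ as group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We associate to every complete separable metric space $X$ an ICC group $G_X$ on six generators, so that $L(G_X)$ and $L(G_{X'})$ are isomorphic, or just stably isomorphic, exactly when $X$ and $X'$ are isometric. Thus W$^*$-equivalence of finitely generated groups is a complete orbit equivalence relation. In particular, it is not Borel and is not classifiable by countable structures.
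\end{abstract}
\maketitle

\section{Introduction.}

A countable group $G$ with infinite conjugacy classes (ICC) generates a II$_1$ factor $L(G)$ through its regular representation. Two such groups are W$^*$-{\it equivalent} if their factors are isomorphic, and {\it stably} W$^*$-{\it equivalent} if $L(G)\simeq L(G')^t$ for some $t>0$. The problem of classifying groups up to these relations goes back to Murray and von Neumann \cite{MvN43}.

Some groups are determined by their factors (\cite{IPV13,CIOS23}). Others are far from it. All amenable ICC groups are W$^*$-equivalent (\cite{Co76}), and many free products and amalgams give interpolated free group factors (\cite{Dy93,PS18}), all of which have now been announced to be isomorphic (\cite{OAI26}; see also \cite{Sh26}). One is led to ask how hard the classification problem is as a whole.

The usual measure of hardness is Borel reducibility (\cite{Hj00}). An equivalence relation is a {\it complete orbit equivalence relation} if it is Borel reducible to the orbit relation of a Borel action of a Polish group, and every such orbit relation is Borel reducible to it. Examples are isometry of complete separable metric spaces (\cite{GK03,Cl12}), isomorphism of separable C$^*$-algebras (\cite{Sa16}) and homeomorphism of compact metric spaces (\cite{Zi16}). Isomorphism of countable groups is strictly simpler. Isomorphism of finitely generated groups is simpler still, being a Borel relation with countable classes.

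The closest earlier results are due to Sasyk and T\"ornquist \cite{ST09a,ST09b}. They showed that isomorphism of separable II$_1$ factors reduces to an action of the unitary group, and asked whether it is universal for such actions. Using group measure space factors, they proved that it is not classifiable by countable structures. For group factors they obtained a weaker lower bound, namely isomorphism of countable graphs. As far as we know, it has remained open whether group factors are classifiable by countable structures, and whether W$^*$-equivalence of finitely generated groups is Borel. We answer both questions and determine the complexity exactly.

\begin{theorem}\label{main}
To each nonempty complete separable metric space $X$, given with a dense sequence, one can associate in a Borel way an ICC group $G_X$ on six generators, so that the following are equivalent:

$(i)$ $X$ and $X'$ are isometric;

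$(ii)$ $L(G_X)\simeq L(G_{X'})$;

$(iii)$ $L(G_X)\simeq L(G_{X'})^t$ for some $t>0$.

\noindent Consequently, W$^*$-equivalence and stable W$^*$-equivalence of finitely generated ICC groups are complete orbit equivalence relations.
\end{theorem}

Our starting point is an idea of Popa and Shlyakhtenko \cite{PS18}. To realize interpolated free group factors as group factors, they amalgamate along a tower of finite groups, adding at each step free generators that commute with the amalgamated subgroup. The resulting algebra is generated by an operator-valued semicircular system. It therefore depends only on a bimodule, and forgets how the groups cut that bimodule into summands.

Over the hyperfinite factor, their bimodule retains a single real number. We use the same idea over a base with diffuse center, where the bimodule retains a measurable bipartite graph. We tile this graph by compact abelian groups. The tiling determines a graph of groups, and its factor forgets the tiling.

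This construction is carried out in Section 2. In Section 3 we recover the graph from the factor, using the Bass--Serre rigidity of Ioana, Peterson and Popa \cite{IPP08}. Keeping track of an infinite measure space through a rigid subalgebra is inspired by \cite{PV10}, and measure classes of bimodules were used as invariants in \cite{HSV19,KV19}. Section 4 encodes metric spaces. Section 5 passes to finitely generated groups and completes the proof. Section 6 contains some remarks and questions.

\section{A family of groups built from closed sets of projections.}

Let $K=(\ZZ/2)^{\NN}$, with Haar measure $\mu$. Sets of projections in abelian von Neumann algebras carry the topology of (local) convergence in measure.

\begin{definition}
A {\it configuration} is a sequence $\cP=(\cP_c)_{c\in\NN}$ of closed sets of projections in $L^\infty(K)$, each containing $0$ and $1$. We call the indices $c$ {\it colors}. Two configurations are {\it isomorphic} if some isomorphism between the von Neumann algebras they generate maps $\cP_c$ onto $\cP'_c$ for every $c$.
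\end{definition}

We will twice use von Neumann's back-and-forth {\it matching argument}. Suppose that each term of either of two sequences in a metric space is a cluster point of the other sequence. Then, for any $\varepsilon_k>0$, the terms can be paired off bijectively so that the $k$-th pair is at distance less than $\varepsilon_k$.

\subsection{The spaces $Y$, $Z$ and $V$}\label{spaces}
Fix a configuration $\cP$. Choose colors $c(n)$ and projections $p_n\in\cP_{c(n)}$ so that every element of $\cP_c$ is a cluster point of $(p_n)_{c(n)=c}$. For a large enough $k_n\geq n$, put $I_n=(\ZZ/2)^{k_n}$ and let $y\mapsto y^{(n)}$ be the projection of $K$ onto the first $k_n$ coordinates. Choose $O_n\subset I_n\setminus\{0\}$ with $|O_n|\geq2$, so that $\{y: y^{(n)}\in O_n\}$ differs from the support of $p_n$ by a set of measure less than $2^{-n}$. Fix a nonzero $i_n\in I_n$ and set
$$\mathcal L_n=\{y\mapsto T(y^{(n)}) : T\in GL(I_n),\ T^{-1}(i_n)\in O_n\}.$$
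If $y^{(n)}\neq0$, the set $\{\lambda(y):\lambda\in\mathcal L_n\}$ omits $0$, and it contains $i_n$ exactly when $y^{(n)}\in O_n$. It contains every other point of $I_n$, because $GL(I_n)$ is transitive on pairs of distinct nonzero vectors and $O_n\setminus\{y^{(n)}\}\neq\emptyset$.

Let $I=\bigsqcup_nI_n$, and give the points of $I_n$ the color $c(n)$. For $i\in I_n$ put $q_i=p_n$ if $i=i_n$, $q_i=0$ if $i=0$, and $q_i=1$ otherwise. The cluster points of the $q_i$ of color $c$ form exactly the set $\cP_c$. Put $\beta(y)=\{i\in I:q_i(y)=1\}$. By the Borel--Cantelli lemma, for almost every $y\in K$,
\begin{equation}\label{eq:BC}
\{\lambda(y):\lambda\in\mathcal L_n\}=\beta(y)\cap I_n\quad\text{for all large }n.
\end{equation}

We now define three measure spaces. Each is a countable disjoint union of compact abelian groups, called {\it pieces}, with their Haar probability measures. Every piece listed below is taken in infinitely many copies.

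$(Y)$ For each $r\geq0$ and each $F\subset I_1\sqcup\dots\sqcup I_r$ there is a piece $K^3=\{(y_1,y_2,y_3)\}$. It comes with {\it admissible} surjective homomorphisms onto the groups $I_n$. For $n>r$ these are the maps $y\mapsto\lambda(y_1)$ with $\lambda\in\mathcal L_n$. For $n\leq r$ there is one for each $i\in F\cap I_n$, which reads off $k_n$ coordinates of $y_2$; different points of $F$ use disjoint sets of coordinates. For $y\in Y$, let $\gamma(y)\subset I$ be the set of values of the admissible maps at $y$.

$(Z)$ For each $n$ there is a piece $I_n\times K$, of color $c(n)$. Let $i:Z\to I$ be the first coordinate.

$(V)$ For each piece $Y_0$ of $Y$, each piece $Z_0=I_n\times K$ of $Z$ and each admissible $\lambda:Y_0\to I_n$, there is a piece $\{(y,z)\in Y_0\times Z_0:\lambda(y)=i(z)\}\times K$. Let $\pi_Y:V\to Y$ and $\pi_Z:V\to Z$ be the coordinate maps.

Each piece of $V$ maps onto $Y_0$, onto $Z_0$, and onto a finite index subgroup of $Y_0\times Z_0$. The image of the measure of $V$ in $Y\times Z$ is equivalent to the product measure restricted to the bipartite graph
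$$\mathcal R=\{(y,z): i(z)\in\gamma(y)\}.$$
We give the pieces of $Y$ and of $V$ two new colors. For two configurations $\cP,\cP'$, an {\it isomorphism of diagrams} is a color preserving nonsingular isomorphism $V\sqcup Y\sqcup Z\to V'\sqcup Y'\sqcup Z'$ that intertwines the maps $\pi_Y$ and the maps $\pi_Z$.

\begin{lemma}\label{diagram}
If $\cP$ and $\cP'$ are isomorphic, there is a measure preserving isomorphism of their diagrams, whatever choices were made above. Conversely, if the diagrams are isomorphic, so are $\cP$ and $\cP'$.
\end{lemma}

\begin{proof}
Let $m$ be the measure class on $2^I$ generated by the translates of $\beta_*\mu$ under symmetric difference with finite sets. We first check that $\gamma$ sends the measure class of $Y$ to $m$. By \eqref{eq:BC}, $\gamma(y)\triangle\beta(y_1)$ is almost always finite, which gives one direction. For the other, let $J\subset I$ be finite. For almost every $y_1$, the set $J\triangle\beta(y_1)$ agrees with the left side of \eqref{eq:BC} on all $I_n$ with $n$ beyond some $r$. Let $F$ be its intersection with $I_1\sqcup\dots\sqcup I_r$. On the piece indexed by $(r,F)$ we then have $\gamma(y)=J\triangle\beta(y_1)$ for a set of $y_2$ of positive measure. As there are only countably many pairs $(r,F)$, the claim follows.

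Let $\varphi$ be an isomorphism of $\cP$ with $\cP'$. The matching argument, applied in each color, gives a color preserving bijection $\sigma:I\to I'$ with $\sum_i\|\varphi(q_i)-q'_{\sigma(i)}\|_1<\infty$. So, almost everywhere, $\varphi(q_i)=q'_{\sigma(i)}$ for all but finitely many $i$. The joint laws of $(q_i)$ and $(\varphi(q_i))$ are equivalent. Hence $\sigma$ carries $m$ to $m'$.

Now consider the maps $\gamma:Y\to2^I$, $i:Z\to I$ and $(\pi_Y,\pi_Z):V\to\mathcal R$. None of them depends on the last factor $K$ of a piece, and every piece is repeated infinitely often. So their conditional measures are infinite and nonatomic. Each of the three spaces is therefore isomorphic, over its base, to the product of the base with $(\mathbb R,dx)$, and any measure in the right class can be used on the base. It follows that $\sigma$ lifts to measure preserving isomorphisms $Y\to Y'$ and $Z\to Z'$. Their product carries $\mathcal R$ to $\mathcal R'$, and lifts in turn to a measure preserving isomorphism $V\to V'$.

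Conversely, an isomorphism of diagrams carries $\mathcal R$ to $\mathcal R'$. The section of $\mathcal R$ at $z$ is $C_{i(z)}$, where $C_i=\{y:i\in\gamma(y)\}$. So, for each color $c$, the isomorphism $L^\infty(Y)\to L^\infty(Y')$ maps the set of projections $\{1_{C_i}: i\text{ has color }c\}$ onto the corresponding set for $\cP'$. These projections are pairwise distinct, since $m$ is invariant under changing one coordinate. By \eqref{eq:BC}, $1_{C_i}(y)-q_i(y_1)\to0$ almost everywhere as $i\to\infty$. So the accumulation points of this set form exactly the copy of $\cP_c$ given by the normal embedding $L^\infty(K)\subset L^\infty(Y)$ dual to $y\mapsto y_1$. Thus $\cP\simeq\cP'$.
\end{proof}

For each color, fix a torsion-free cocompact lattice in some $Sp(n,1)$, $n\geq2$, using different $n$ for different colors. These groups are ICC and have property (T). Their Cowling--Haagerup constants $\Lambda_{cb}=2n-1$ are finite and distinct (\cite{CH89}).

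\begin{definition}\label{group}
For a piece $v$, let $A_v$ be its dual group, let $\Gamma_v$ be the lattice of its color, and put $G_v=\Gamma_v\times A_v$. Form a graph of groups whose vertices are the pieces, with vertex groups $G_v$. Join each piece $v$ of $V$ to each piece $w$ of $Y\sqcup Z$ by infinitely many edges $e$ with edge group $B_e=\{1\}$. If $\pi_Y$ or $\pi_Z$ maps $v$ onto $w$, add infinitely many edges with $B_e=A_w$, embedded in $A_v$ by the dual map $\iota_e$. Let $G(\cP)$ be the fundamental group, taken with respect to a maximal tree of edges with trivial group.
\end{definition}

Thus $G=G(\cP)$ is generated by the $G_v$ and by elements $t_e$ with $t_ebt_e^{-1}=\iota_e(b)$ for $b\in B_e$, where $t_e=1$ on the maximal tree. It has $\mathbb F_\infty$ as a free factor. So $G$ is ICC and $L(G)$ is full.

\subsection{Operator-valued semicircular systems}\label{semi}
We recall what we need from \cite{Sh98,Sh99}. The Fock space construction is the same for finite and semifinite traces.

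(a) Let $(N,\Tr)$ be semifinite, and let $\mathcal K$ be a Hilbert $N$-bimodule with an anti-unitary involution $J$ satisfying $J(a\xi b)=b^*J(\xi)a^*$. On $L^2(N)\oplus\bigoplus_{k\geq1}\mathcal K^{\otimes_Nk}$, the algebra $N$ and the operators $s(\xi)=\ell(\xi)+\ell(\xi)^*$, for bounded $J$-fixed vectors $\xi$, generate a von Neumann algebra $\Phi(N,\mathcal K)$. It has the trace $\Tr\circ E_N$, whose $L^2$-space is the Fock space. Up to trace preserving isomorphism, it depends only on $(N,\Tr,\mathcal K,J)$.

(b) It suffices to use a family of vectors $\xi$ generating $\mathcal K$ as a bimodule, since the resulting subalgebra has the same $L^2$-space.

(c) Suppose that $\cM$ is generated by $N$ and by self-adjoint elements $s_e$, where $s_e$ is semicircular with values in a subalgebra $\mathcal B_e\subset N$ of finite trace, with covariance $\eta_e$. Put $\mathcal C_e=W^*(\mathcal B_e,s_e)$. Suppose that $E_N(x_1a_1x_2\cdots a_{k-1}x_k)=0$ whenever $x_j\in\mathcal C_{e_j}\ominus\mathcal B_{e_j}$, $a_j\in N$, and $E_{\mathcal B_{e_j}}(a_j)=0$ if $e_j=e_{j+1}$. Then the $s_e$ form an $N$-valued semicircular system with covariances $\eta_e\circ E_{\mathcal B_e}$. So $\cM=\Phi(N,\bigoplus_e\overline{Ns_eN})$, with $J$ given by the adjoint.

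\subsection{A description of the algebra $L(G)$}\label{descr}
Let $\mathcal V$ be the set of pieces, and put
$$\cM=L(G)\ovt B(\ell^2\mathcal V),\qquad N=\bigoplus_{v\in\mathcal V}L(G_v)\otimes e_{vv},\qquad 1_v=1\otimes e_{vv}.$$
With $\Tr(1_v)=1$, the center of $N$ is $L^\infty(V\sqcup Y\sqcup Z)$, with its given measure. For an edge $e$ from $v$ to $w$, consider the $N$-bimodule $\mathcal H_e=\ell^2(G_v)\otimes_{L(B_e)}\ell^2(G_w)$. Let $\mathcal H=\bigoplus_e\mathcal H_e$.

\begin{proposition}\label{phi}
$\cM=\Phi(N,\mathcal H\oplus\overline{\mathcal H})$, where $J$ exchanges the two summands.
\end{proposition}

\begin{proof}
The algebra $\cM$ is generated by $N$ and the elements $t_e\otimes e_{vw}$, since the edges of the maximal tree supply matrix units. Split each infinite family of parallel edges with the same edge group into pairs $\{e,e'\}$. The element $z_e=t_e^{-1}t_{e'}$ has infinite order and commutes with $B_e$. Let $k:\mathbb T\to(0,2]$ be an injective Borel function with the quarter-circle distribution. Put
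$$c_e=t_ek(z_e)\otimes e_{vw},\qquad s_e=c_e+c_e^*,\qquad \mathcal B_e=L(\iota_eB_e)\otimes e_{vv}\oplus L(B_e)\otimes e_{ww}.$$
By polar decomposition, $\mathcal C_e=W^*(\mathcal B_e,s_e)$ contains $t_e\otimes e_{vw}$ and $t_{e'}\otimes e_{vw}$. So $N$ and the $s_e$ generate $\cM$.

We have $\mathcal C_e=L(B_e)\ovt M_2(L(\ZZ))$, with $\mathcal B_e=L(B_e)\otimes\mathbb C^2$ and $s_e=1\otimes\left(\begin{smallmatrix}0&k\\k&0\end{smallmatrix}\right)$. The even moments of $k$ are the Catalan numbers. So $s_e$ is $\mathcal B_e$-valued semicircular, with covariance the flip of $\mathbb C^2$.

The space $\mathcal C_e\ominus\mathcal B_e$ is spanned by the $\mathcal B_e$-multiples of nonempty reduced paths in the two edges $e,e'$. Hence the words in \S\ref{semi}(c) are spanned by reduced words of positive length in the graph of groups. They are orthogonal to $N$ by the normal form theorem (\cite{Se80}). Finally, $\overline{Ns_eN}\simeq\mathcal H_e\oplus\overline{\mathcal H_e}$. Keeping one edge from each pair does not change $\mathcal H$, as all multiplicities are infinite.
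\end{proof}

\begin{corollary}\label{forward}
If $\cP\simeq\cP'$, then $L(G(\cP))\simeq L(G(\cP'))$.
\end{corollary}

\begin{proof}
We describe $N$ and $\mathcal H$ without reference to the pieces. The algebra $N$ is the direct integral over $V\sqcup Y\sqcup Z$ of the factors $L(\Gamma_\xi)$, where $\Gamma_\xi$ is the lattice of the color of $\xi$. Write $N_V$ and $N_{Y\sqcup Z}$ for its parts over $V$ and over $Y\sqcup Z$. Then $\mathcal H$ is an infinite multiple of
$$\big(L^2(N_V)\otimes L^2(N_{Y\sqcup Z})\big)\ \oplus\bigoplus_{\pi\in\{\pi_Y,\pi_Z\}}\int_V^\oplus\ell^2(\Gamma_\xi)\otimes\ell^2(\Gamma_{\pi(\xi)})\,d\xi.$$
In the last term, $N$ acts on the left through its fiber at $\xi$ and on the right through its fiber at $\pi(\xi)$. So $(N,\Tr,\mathcal H)$ depends only on the diagram, up to measure preserving isomorphism. Lemma \ref{diagram}, Proposition \ref{phi} and \S\ref{semi}(a) give a trace preserving isomorphism $\cM\simeq\cM'$. Now cut down by projections of trace one.
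\end{proof}

\section{Recovering the configuration from the factor.}

\subsection{Intertwining}\label{facts}
Following \cite{Po06b}, we write $Q\prec B$ inside $\cM$ if there are projections $p\in Q$ and $q\in B$, a normal unital homomorphism $\phi:pQp\to qBq$, and a nonzero partial isometry $x\in p\cM q$ with $ax=x\phi(a)$ for all $a\in pQp$. We use three known facts.

(a) Let $Q$ be a II$_1$ factor with property (T), contained in an amplification of $L(G)$. If $G=G_1*_CG_2$, then $Q\prec L(G_1)$ or $Q\prec L(G_2)$ (\cite[Theorem 5.1]{IPP08}). If $G$ is an increasing union of subgroups $G_n$, then $Q\prec L(G_n)$ for some $n$. If $G/G_0$ is amenable, then $Q\prec L(G_0)$ (see \cite{Po06a}). These statements can be iterated. Indeed, $\phi(pQp)$ again has property (T), and we may take $q$ to be the support of $E_B(x^*x)$, so that successive intertwiners have nonzero product.

(b) Let $v,w$ be vertices of a graph of groups with fundamental group $G$. Let $Q\subset qL(G_v)q$ satisfy $Q\not\prec L(B)$ inside $L(G_v)$ for all edge groups $B$ at $v$. Suppose that $x\in qL(G)$ and $Qx\subset\sum_{k=1}^nx_kL(G_w)$. Then $x\in L(G_v)$ if $w=v$, and $x=0$ otherwise. For amalgams this is \cite[Theorem 1.1]{IPP08}. The general case is the same mixing argument: unless $w=v$ and $g\in G_v$, the group $G_v\cap gG_wg^{-1}$ is conjugate in $G_v$ to a subgroup of an edge group.

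(c) The constant $\Lambda_{cb}$ of a finite von Neumann algebra does not increase on passing to subalgebras of amplifications. We have $\Lambda_{cb}(L(G))=\Lambda_{cb}(G)$. This constant is multiplicative under direct products, equals $1$ for amenable groups, and is infinite for $SL_3(\ZZ)$ (\cite{CH89,Ha16}).

\medskip
Call a finite von Neumann algebra $N\subset1_N\cM1_N$ {\it absorbing} if, for each projection $p\in N$, every $x\in p\cM1_N$ with $pNp\,x\subset\sum_{k=1}^nx_kN$ lies in $N$. Say that a partial isometry $x$ {\it carries} $N_1$ to $N_2$ if $xx^*\in N_1$, $x^*x\in N_2$ and $x^*N_1x\subset N_2$. The next two lemmas are variants of standard arguments, and will be used again in Section 5.

\begin{lemma}\label{carry}
Let $z$ be a central projection of $N_1$, and let $Q\subset N_1z$ be a factor with $N_1z=Q\vee(Q'\cap z\cM z)$. Suppose that $(p,q,\phi,x)$ implements $Q\prec N_2$, and that $\phi(pQp)'\cap q\cM q\subset N_2$. Then $x$ carries $N_1$ to $N_2$.
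\end{lemma}

\begin{proof}
The projection $xx^*$ commutes with $pQp$, so it lies in $p(Q'\cap z\cM z)\subset N_1$. For $d\in Q'\cap z\cM z$, the element $x^*dx$ commutes with $\phi(pQp)$, so it lies in $N_2$. Hence $x^*adx=\phi(a)x^*dx\in N_2$ for all $a\in pQp$. The elements $ad$ span a dense subspace of $pN_1p$.
\end{proof}

\begin{lemma}\label{conj}
Let $N_1,N_2\subset\cM$ be absorbing. Suppose that each nonzero central projection of $N_1$ dominates the range of a nonzero partial isometry carrying $N_1$ to $N_2$, and likewise with $N_1,N_2$ exchanged. Then there is a partial isometry $x$ such that $p=xx^*\in N_1$ and $q=x^*x\in N_2$ have full central support, and $x^*N_1x=qN_2q$.
\end{lemma}

\begin{proof}
Call $x$ {\it good} if $x$ carries $N_1$ to $N_2$ and $x^*$ carries $N_2$ to $N_1$. We first show that any nonzero $x$ carrying $N_1$ to $N_2$ can be cut down to a nonzero good one.

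Write $p=xx^*$ and $q=x^*x$. Choose $y\neq0$ carrying $N_2$ to $N_1$, with $r=yy^*$ below the central support of $q$. There are a central projection $z\in N_2$ and finitely many partial isometries $n_k\in N_2$ with $0\neq zq=\sum_kn_kn_k^*$ and $n_k^*n_k\leq r$. The projection $xzx^*$ commutes with $pN_1p$, so it lies in $N_1$. We may thus replace $x$ by $xz$. The space $xN_2y$ is a left $pN_1p$-module, and
$$xN_2y\subset\sum_kxn_ky\,(y^*N_2y)\subset\sum_k(xn_ky)N_1.$$
So $xN_2y\subset N_1$. For $a\in N_2$ we get $xax^*=\sum_k(xan_ky)(xn_ky)^*\in N_1$. Hence $x$ is good.

Next let $x,x'$ be good, and suppose that $x^*x$ and $x'^*x'$ are not centrally orthogonal in $N_2$. Take a nonzero partial isometry $n\in x^*xN_2x'^*x'$. Then $u=xnx'^*$ carries $N_1$ to itself, so $u\in N_1$ by absorption. Hence $xx^*$ and $x'x'^*$ are not centrally orthogonal in $N_1$. The converse holds by symmetry. The required $x$ is the sum of a maximal family of nonzero good partial isometries with centrally orthogonal ranges.
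\end{proof}

We return to $G=G(\cP)$ and the notation of \S\ref{descr}.

\begin{lemma}\label{T}
Let $G_0$ be a countable group, and let $Q$ be a II$_1$ factor with property (T) in an amplification of $L(G\times G_0)$. Then $Q\prec L(G_v\times G_0)$ for some piece $v$.
\end{lemma}

\begin{proof}
The group $G$ is a multiple HNN extension of the free product $G_*$ of the $G_v$. Add a free generator $a_e$ for each stable letter $t_e$, and put $b_e=a_et_e^{-1}$. The relations become $a_eba_e^{-1}=b_e\iota_e(b)b_e^{-1}$. This exhibits $G*\mathbb F_\infty$ as the amalgam of $G_**\langle a_e\rangle_e$ and $G_**\langle b_e\rangle_e$ over the free product of $G_*$ and the groups $a_eB_ea_e^{-1}$.

Infinitely many stable letters of $G$ have trivial edge group. So there is an isomorphism $G*\mathbb F_\infty\simeq G$ that is the identity on $G_*$. Each side of the amalgam is an increasing union of finite free products of groups $G_v$ and copies of $\ZZ$. Take direct products with $G_0$ and apply \S\ref{facts}(a) repeatedly.
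\end{proof}

As a bimodule over the center of $N$, the space $L^2(\cM)$ defines a measure class on $(V\sqcup Y\sqcup Z)^2$.

\begin{lemma}\label{atoms}
Restrict this class to $V\times(Y\sqcup Z)$ and disintegrate it over $V$. For almost every $\xi\in V$, the conditional class has exactly two atoms, $\pi_Y(\xi)$ and $\pi_Z(\xi)$.
\end{lemma}

\begin{proof}
Let $v$ be a piece of $V$ and $w$ a piece of $Y\sqcup Z$. Then $1_vL^2(\cM)1_w=\ell^2(G)$, with $A_v$ acting on the left and $A_w$ on the right. For $g\in G$ put $S_g=A_w\cap g^{-1}A_vg$. The spectral measure of $\delta_g$ is the Haar measure of
$$\{(\xi,\eta):\xi(gbg^{-1})=\eta(b)\text{ for all }b\in S_g\}.$$
Its conditional measures over $\xi$ are nonatomic unless $S_g$ has finite index in $A_w$.

In that case $S_g$ is infinite. It fixes the geodesic in the Bass--Serre tree between the vertices with stabilizers $G_w$ and $g^{-1}G_vg$. At a vertex lying over a piece of $Y\sqcup Z$, all infinite edge stabilizers coincide. At a vertex lying over a piece of $V$ there are two of them, coming from $\pi_Y$ and $\pi_Z$. They have finite intersection, because the piece has finite index image in $Y_0\times Z_0$. So all edges of the geodesic have stabilizer $A_w$ and lie over edges ending at $w$.

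In particular, $v$ maps onto $w$. Since edge groups are central in vertex groups, conjugation by $g$ restricts on $A_w$ to the dual embedding $A_w\to A_v$. So the spectral measure lives on the graph of $\pi_Y$ or of $\pi_Z$. Both graphs occur, as one sees by taking $g=t_e$.
\end{proof}

\begin{theorem}\label{config}
If $L(G(\cP))$ and $L(G(\cP'))$ are stably isomorphic, then $\cP\simeq\cP'$.
\end{theorem}

\begin{proof}
We may identify $\cM$ with $\cM'$, possibly rescaling the trace. All edge groups are abelian, and a type II algebra does not intertwine into an abelian one. So \S\ref{facts}(b) shows that $N$ and $N'$ are absorbing. It also shows that they contain the relative commutants of their type II subalgebras in the corresponding corners.

Let $z\leq1_v$ be a nonzero central projection of $N$, and put $Q=L(\Gamma_v)z$. Then $Q'\cap z\cM z=L(A_v)z$, and Lemma \ref{T} gives $Q\prec N'$. So Lemma \ref{carry} applies. The situation is symmetric, and Lemma \ref{conj} gives $x$ with $x^*Nx=qN'q$, where $p=xx^*$ and $q=x^*x$ have full central support.

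The formula $dx=x\theta(d)$ defines an isomorphism $\theta$ from the center of $N$ onto the center of $N'$. By \S\ref{facts}(c), nonzero corners of $L(G_v)$ and $L(G'_w)$ can only be isomorphic if $v$ and $w$ have the same color. So $\theta$ preserves colors.

The map $\zeta\mapsto x^*\zeta x$ identifies $pL^2(\cM)p$ with $qL^2(\cM)q$, as bimodules over the centers. Cutting by projections of full central support does not change the measure classes. By Lemma \ref{atoms}, $\theta$ therefore intertwines the maps $\pi_Y$ and the maps $\pi_Z$. Now apply Lemma \ref{diagram}.
\end{proof}

\section{Configurations arising from metric spaces.}

We first embed a metric space in an abelian Polish group, and then present that group as a quotient of a closed group of projections. Presentations by groups of $\ell^1$ type go back to Shkarin and to Gao and Pestov (see \cite{GP03}). The uniqueness argument below resembles that of Lindenstrauss and Rosenthal \cite{LR69} for quotients of $\ell^1$.

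\subsection{The groups $H$ and $\mathcal S$}
Let $(X,d)$ be a nonempty complete metric space with a dense sequence $(x_n)$. Replacing $d$ by $d/(1+d)$, we assume that $d\leq1$. The finite subsets of $X$ form a group under symmetric difference, which we write additively. Give a pair $\{x,x'\}$ the cost $d(x,x')$, and a singleton the cost $1$. Let $\|F\|$ be the infimum of the total costs of the expressions of $F$ as a sum of pairs and singletons. Let $H$ be the separated completion.

View singletons as edges to an extra point at distance $1$ from all of $X$. An expression of $\{x\}$ then contains a path from $x$ to the extra point, and an expression of $\{x,x'\}$ contains a path from $x$ to $x'$. So $\|\{x\}\|=1$, and $X$ embeds isometrically as a closed subset of $H\setminus\{0\}$. The subgroup $D$ generated by the $x_n$ is dense in $H$.

Fix once and for all a sequence $(w_j)_{j\in\NN}$ in $\{1,\frac12,\frac14,\dots\}$ that takes each value infinitely often. Let $\mathcal S$ be the group of subsets $S\subset\NN$ with $w(S)=\sum_{j\in S}w_j<\infty$. It is complete for the norm $w$. Choose $h_j\in D$ so that, for each value $w$, the $h_j$ with $w_j=w$ list the set $\{h\in D:\|h\|<2w\}$, each element infinitely often. Define a continuous homomorphism
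$$\partial:\mathcal S\to H,\qquad\partial S=\sum_{j\in S}h_j.$$

If $0<\|h\|<2$, there are arbitrarily large $j$ with $w_j\leq\|h\|$ and $\|h+h_j\|\leq\|h\|/2$. Iterating this, we find that for every $j_0$,
\begin{equation}\label{eq:lift}
\|h\|<2\quad\Longrightarrow\quad h=\partial S\ \text{ for some }S\subset(j_0,\infty)\text{ with }w(S)\leq2\|h\|.
\end{equation}
Elements of norm less than $2$ generate $H$, so $\partial$ is onto.

Let $\omega\subset\NN$ be the random set that contains each $j$ independently with probability $w_j/4$. This probability space is nonatomic, and we identify it with $(K,\mu)$ in a fixed way. For $S\in\mathcal S$, the set $S\cap\omega$ is almost surely finite. Let $\chi_S$ be the indicator function of the event that $|S\cap\omega|$ is odd. Then $\chi_{S+S'}=\chi_S+\chi_{S'}$ mod $2$, and
$$\int\chi_S\,d\mu=\frac12\Big(1-\prod_{j\in S}\big(1-\frac{w_j}2\big)\Big)<\frac12.$$
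So $\chi$ is a homeomorphism of $\mathcal S$ onto a closed set of projections that does not contain $1$.

Index the colors by $\{0\}\cup\mathbb Q_{>0}$, and define the configuration $\cP(X)$ by
$$\cP_0=\{0,1\}\cup\{\chi_S:\partial S\in X\},\qquad\cP_r=\{1\}\cup\overline{\{\chi_S:\|\partial S\|<r\}}\quad(r>0).$$

\begin{proposition}\label{metric}
$\cP(X)\simeq\cP(X')$ if and only if $X$ and $X'$ are isometric.
\end{proposition}

\begin{proof}
We have $\bigcup_{r>0}\cP_r\setminus\{1\}=\chi(\mathcal S)$ and $\|\partial S\|=\inf\{r>0:\chi_S\in\cP_r\}$. So an isomorphism of configurations gives a group automorphism of $\mathcal S$ that takes $\|\partial(\cdot)\|$ to $\|\partial'(\cdot)\|$, and $\partial^{-1}(X)$ onto $\partial'^{-1}(X')$. This induces an isometry of $X$ onto $X'$.

Conversely, an isometry identifies the pairs $X\subset H$ and $X'\subset H'$. We then have two sequences $(h_j)$ and $(h'_j)$ in $H$. Apply the matching argument for each value of $w_j$. After a permutation of $\NN$ that preserves the weights, and hence the law of $\omega$, we may assume that
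$$\|h_j+h'_j\|\leq w_j/4\quad\text{for all }j,\qquad\sum_j\|h_j+h_j'\|<\infty.$$
By \eqref{eq:lift}, choose $S_j\subset(j,\infty)$ with $\partial S_j=h_j+h'_j$, $w(S_j)\leq w_j/2$ and $\sum_jw(S_j)<\infty$. Put $\Theta(S)=S+\sum_{j\in S}S_j$. Since $w(\Theta(S)+S)\leq w(S)/2$, the Neumann series shows that $\Theta$ is an automorphism of $\mathcal S$. Clearly $\partial\Theta=\partial'$.

It remains to implement $\Theta$ on the measure space. Let $\Omega_0$ be the set of those $\omega$ that have finite intersection with $\bigcup_jS_j$. It is a subgroup of $2^{\NN}$ of full measure, and it contains the finite sets. For $\omega\in\Omega_0$ put $L\omega=\{j:|\omega\cap S_j|\text{ is odd}\}$. Since $S_j\subset(j,\infty)$, the set $L\omega$ is finite, and $L$ strictly lowers the largest element of a finite set. So $L$ is locally nilpotent, and $T=1+L$ is a bijection of $\Omega_0$. It changes finitely many coordinates of each point, hence is nonsingular.

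We have $\chi_S\circ T=\chi_{\Theta(S)}$ for finite $S$, and then for all $S\in\mathcal S$ by continuity. So composition with $T$ maps $\{\chi_S:\partial'S\in C\}$ onto $\{\chi_S:\partial S\in C\}$ for every $C\subset H$. It therefore maps $\cP(X')$ onto $\cP(X)$.
\end{proof}

\subsection{Borel choices}\label{borel}
The finite sets $S$ with $\|\partial S\|<r$ give, together with $1$, a dense subset of $\cP_r$. The finite sets with $\partial S\in\{x_n:n\in\NN\}$ give, together with $0$ and $1$, a dense subset of $\cP_0$. Indeed, one truncates $S$, and then corrects $\partial S$ to a nearby $x_n$ by adding one index of small weight.

These conditions on $S$ are Borel in the matrix $(d(x_n,x_m))_{n,m}$. Every choice made here and in Section 2 can thus be made by taking the first item in a fixed countable list that satisfies a Borel condition. So $G(\cP(X))$ is a Borel function of this matrix.

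\section{Passing to finitely generated groups.}

We use a variant of the wreath product embedding of B.~H. and H.~Neumann \cite{NN59}. The group it produces depends on a choice of generators. The classification of actions of amenable groups shows that its factor does not.

\subsection{The groups $\tilde G$ and $\hat G$}
Let $G=G(\cP)$. Writing $G=G_1*\langle t\rangle$, we see that $G$ is generated by the elements $gt$ with $g\in G_1$. So it has a generating sequence $(g_n)_{n\geq1}$ of elements of infinite order.

Let $W=\ZZ^2\wr\ZZ$ act on $\Delta=\ZZ\times\ZZ^2$, by translating the individual planes $\{m\}\times\ZZ^2$ and by shifting them. The action is transitive, and every nontrivial element moves infinitely many points. Consider the rays $R_n=\{(2^n,(k,kn)):k\geq0\}$. Let $f\in G^\Delta$ be equal to $g_n$ on $R_n$, and to $1$ elsewhere. Put
$$\tilde G=\langle f,W\rangle\subset G^\Delta\rtimes W.$$

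If $\sigma_n\in W$ translates the plane $\{2^n\}\times\ZZ^2$ by $(1,n)$, then $f\,\sigma_n(f)^{-1}$ is supported at one point, where its value is $g_n$. So $\tilde G$ contains the direct sum $G^{(\Delta)}$, as a normal subgroup. Identify $G$ with the summand at a fixed point of $\Delta$, and put
$$\hat G=\tilde G*_G(G\times SL_3(\ZZ)).$$
This group is generated by $f$, three elements of $W$ and two elements of $SL_3(\ZZ)$. Write $M=L(G)$ and $P_0=L(SL_3(\ZZ))$. By \S\ref{facts}(b), $P_0'\cap L(\hat G)=M$. In particular $\hat G$ is ICC.

\begin{lemma}\label{quot}
The group $\Sigma=\tilde G/G^{(\Delta)}$ is solvable. As a group generated by $W$ and the class of $f$, it does not depend on $G$ or on $(g_n)$.
\end{lemma}

\begin{proof}
Fix $\sigma,\sigma'\in W$. There is at most one pair $n\neq m$ for which $\sigma R_n$ and $\sigma'R_m$ lie in the same plane, since a nonzero difference $2^n-2^m$ determines $n$ and $m$. For that pair the two rays have different directions, so they meet in at most one point.

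Consider a product of translates $\sigma_j(f)^{\pm1}$. Outside a finite subset of $\Delta$, its value at a point is therefore $g_n^a$, where $n$ and $a$ depend only on the word and the point. As the $g_n$ have infinite order, whether the product lies in $G^{(\Delta)}$ depends only on the word. Moreover, the translates of $f$ commute modulo $G^{(\Delta)}$. So $\Sigma$ is an extension of $W$ by an abelian group.
\end{proof}

\begin{proposition}\label{fg1}
If $L(G)\simeq L(G')$, then $L(\hat G)\simeq L(\hat G')$.
\end{proposition}

\begin{proof}
Identify $L(G')$ with $M$, and let $\mathcal N$ be the McDuff factor $\ovt_\Delta M$. By Lemma \ref{quot}, $L(\tilde G)$ and $L(\tilde G')$ are crossed products of $\mathcal N$ by cocycle actions $\alpha,\alpha'$ of the same amenable group $\Sigma$. Both $\alpha_s$ and $\alpha'_s$ are compositions of an infinite tensor product of inner automorphisms with the same permutation of the tensor factors. So $\alpha'_s\alpha_s^{-1}$ is approximately inner.

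Both actions are centrally free. Indeed, a lift of $s\neq1$ either moves infinitely many points of $\Delta$, or is a function with infinite support. Since $G$ has trivial center, in either case the lift fails to commute with infinitely many of the summands of $G^{(\Delta)}$. This gives a central sequence of group unitaries $u_k$ with $\alpha_s(u_k)\perp u_k$.

By Ocneanu's vanishing theorem \cite{Oc85}, a centrally free cocycle action of a countable amenable group on a McDuff factor can be perturbed to an action. So we may assume that $\alpha,\alpha'$ are actions. We then use Masuda's form of Ocneanu's classification \cite{Ma07}: two centrally free actions of a countable amenable group on a McDuff factor, which differ by approximately inner automorphisms, are cocycle conjugate through an approximately inner automorphism $\theta$. We obtain an isomorphism $L(\tilde G)\to L(\tilde G')$ that restricts to $\theta$ on $\mathcal N$.

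Write $\mathcal N=M\ovt M^c$ and $\theta=\lim_k\Ad v_k$. Since $M$ is full, Connes' spectral gap theorem \cite{Co76} shows that $v_k^*v_l$ is $\|\cdot\|_2$-close to a unitary of $M^c$ for large $k,l$. After passing to a subsequence and multiplying on the right by unitaries of $M^c$, the $v_k$ converge to a unitary $v$. It satisfies $\theta|_M=\Ad v|_M$. Composing with $\Ad v^*$, we get an isomorphism $L(\tilde G)\to L(\tilde G')$ that is the identity on $M$. This extends to $L(\hat G)=L(\tilde G)*_M(M\ovt P_0)$.
\end{proof}

\begin{proposition}\label{fg2}
If $L(\hat G)$ and $L(\hat G')$ are stably isomorphic, then so are $M=L(G)$ and $M'=L(G')$.
\end{proposition}

\begin{proof}
We first note that no corner of $P_0$ embeds in an amplification of $L(\tilde G)$. Otherwise, by \S\ref{facts}(a), its image would intertwine into $L(G^{(\Delta)})$, and then into some $L(G^n)$. Applying Lemma \ref{T} $n$ times, it would intertwine into some $L(G_{v_1}\times\dots\times G_{v_n})$. This contradicts \S\ref{facts}(c). The same holds for $\tilde G'$.

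Identify the II$_\infty$ amplifications of $L(\hat G)$ and $L(\hat G')$. Let $N_1=M\ovt P_0$ and $N_2=M'\ovt P_0$ be the two vertex algebras, viewed inside corners. They are absorbing by \S\ref{facts}(b). Let $Q$ be the copy of $P_0$ in $N_1$. By \S\ref{facts}(a) and the first paragraph, $Q\prec N_2$. The image $\phi(pQp)$ does not intertwine into $M'\subset L(\tilde G')$, so its relative commutant lies in $N_2$ by \S\ref{facts}(b). By symmetry, Lemmas \ref{carry} and \ref{conj} apply. They show that $N_1$ and $N_2$ are stably isomorphic.

We may thus write $M\ovt Q=M'\ovt P_0^t$, with $Q\simeq P_0$. Since $G'$ is a free product, the right side is an amalgamated free product over $P_0^t$. The subfactor $Q$ has property (T) and is regular, so $Q\prec P_0^t$ by \cite[Theorems 5.1 and 1.1]{IPP08}. Its relative commutant is a factor. So by \cite[Proposition 12]{OP04}, after a unitary conjugacy there is a decomposition $M'^s\ovt P_0^{t/s}$ with $Q\subset P_0^{t/s}$. Taking commutants gives
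$$M\simeq M'^s\ovt(Q'\cap P_0^{t/s}).$$
The factor $M$ is a free product of diffuse algebras, hence prime (\cite{ChH10}). So the last tensor factor is a matrix algebra.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $G_X=\hat G$, where $G=G(\cP(X))$. Whether a given word in its six generators is trivial is a Borel condition on $G$ and $(g_n)$. So the assignment is Borel, by \S\ref{borel}.

The implication $(i)\Rightarrow(ii)$ follows from Proposition \ref{metric}, Corollary \ref{forward} and Proposition \ref{fg1}. The implication $(ii)\Rightarrow(iii)$ is trivial. The implication $(iii)\Rightarrow(i)$ follows from Proposition \ref{fg2}, Theorem \ref{config} and Proposition \ref{metric}.

Every orbit relation of a Borel Polish group action reduces to isometry of complete separable metric spaces (\cite{GK03,Cl12}). Hence it reduces to both relations in the theorem. In the other direction, $G\mapsto L(G)$ and $G\mapsto L(G)\ovt B(\ell^2)$ are Borel maps into the Effros space of factors, which we take in standard form. For such factors, isomorphism is conjugacy under the unitary group (see \cite{ST09a}).
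\end{proof}

\section{Further remarks}

\subsection{Other classification problems}
Theorem \ref{main} applies to any relation that reduces to a Polish group action. For instance, one can assign in a Borel way a finitely generated ICC group $G_M$ to each separable II$_1$ factor $M$, so that $M\simeq M'$ if and only if $L(G_M)\simeq L(G_{M'})$. Group factors are thus as hard to classify as all II$_1$ factors, and the universality asked about in \cite{ST09b} already holds among them. The same can be done for separable C$^*$-algebras, or for measure preserving transformations up to conjugacy.

A complete orbit equivalence relation is neither Borel nor classifiable by countable structures (\cite{Hj00}). So there is no Borel way of choosing a preferred group, up to isomorphism, in each W$^*$-equivalence class.

\subsection{Free dimension}
In \cite{PS18} the multiplicities of the bimodule carry all the information. Here they are infinite, and only its measure class matters. For this reason the proof does not depend on whether the free group factors are isomorphic, and \cite{OAI26} is not used.

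\subsection{Some questions}
The theorem cannot hold for ICC groups with property (T), since their W$^*$-equivalence classes are countable (\cite{Po07}). Our groups contain large abelian $2$-groups, and we do not know whether torsion can be avoided. We also do not know the complexity of measure equivalence, for which the semicircular argument of Section 2 is not available.

\end{document}
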